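\documentclass[11pt,letterpaper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\M}{\mathcal{M}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\h}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\EA}{\mathbb{E}_{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vt}{\,\overline{\otimes}\,}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}

\begin{document}
\title[Singular masas determined by their invariant]{Singular Masas Determined by Their Measure-Multiplicity Invariant}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct singular masas whose \emph{measure-multiplicity invariant} determines both the masa and the ambient $\mathrm{II}_1$ factor, among all masas of all tracial von Neumann algebras. Every multiplicative subsemigroup of $\mathbb N$ is the \emph{Puk\'anszky invariant} of such a masa. This rigidity comes from a free analogue of the Foia\c{s}--Str\u{a}til\u{a} theorem: for a generic measure $\eta$ on the unit square with Lebesgue marginals, any $L^2$ vector with \emph{left-right-measure} $\eta$, over any masa, is a bounded operator-valued circular element. It follows that $\eta$ is singular to the \emph{left-right-measure} of every masa in the hyperfinite $\mathrm{II}_1$ factor or in a free group factor.
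\end{abstract}
\maketitle

\section{Introduction and Preliminaries}

In what follows $\M$ is a von Neumann algebra with separable predual and a fixed faithful normal tracial state $\tau$, and $A\subset\M$ is a diffuse maximal abelian self-adjoint subalgebra (masa). In the terminology going back to \cite{Di}, $A$ is \emph{Cartan} if the unitaries normalizing it generate $\M$, and \emph{singular} if they all lie in $A$. Masas $A\subset\M$ and $B\subset\N$ are \emph{conjugate} if a trace preserving isomorphism of $\M$ onto $\N$ carries $A$ onto $B$.

The $A,A$-bimodule $L^2(\M)\ominus L^2(A)$ is classified by a measure class, the \emph{left-right-measure}, together with a multiplicity function. This pair is the \emph{measure-multiplicity invariant} $m.m(A)$ of \cite{NS,DSS,M1}. The essential range of the multiplicity function is the older invariant $Puk(A)$ of Puk\'anszky \cite{Pu}. Mukherjee \cite{M2} asked how much of a masa can be read from this bimodule. The strongest possible answer deserves a name.

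\begin{defn}
A masa $A\subset\M$ is \emph{spectrally rigid} if every masa $B$, in any tracial von Neumann algebra, with $m.m(B)=m.m(A)$ is conjugate to $A$.
\end{defn}

For Cartan masas the question is well understood. The bimodule records the Feldman--Moore equivalence relation, and the inclusion is recovered from that relation and a $2$-cocycle \cite{FM,M1}. In particular the Cartan masa of the hyperfinite $\mathrm{II}_1$ factor $\mathcal R$ is spectrally rigid \cite{CFW}. For singular masas the evidence has pointed the other way. The free group factors contain non conjugate singular masas with the same invariant \cite[\S5]{M2}. A Bernoulli masa of $\mathcal R$ has the same invariant as a generator masa of $L(\mathbb F_2)$, so the invariant need not even detect amenability. We know of no singular masa, in any factor, that has been shown to be determined by its bimodule.

We prove that spectrally rigid singular masas exist. There are continuum many, and some have simple multiplicity (Thm.~\ref{rigid}). For these masas the bimodule alone determines the multiplication of the factor.

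The reason is a statement about single vectors. We introduce a class of measures on $[0,1]^2$, which we call \emph{free Kronecker}, and show that it is generic. Suppose an $L^2$ vector over a masa has a left-right-measure in this class, with Lebesgue marginals and diffuse fibres. Then the vector is a bounded operator, and it is circular over the masa (Thm.~\ref{main}). Nothing is assumed about the ambient algebra or about the rest of the bimodule.

This also restricts the values of the invariant. Results for $\mathcal R$ have mostly concerned existence. All Puk\'anszky invariants occur there \cite{Wh}. So does the product class with simple multiplicity \cite[\S3]{M2}, which by the recent solution of Banach's problem \cite{OA} even arises from an action of $\mathbb Z$. In contrast, we show that a generic measure is singular to the left-right-measure of every masa in $\mathcal R$ and in the free group factors. We also exhibit measure classes that contain the product class, satisfy the evident necessary conditions, and belong to no masa at all.

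The model for Thm.~\ref{main} is the theorem of Foia\c{s} and Str\u{a}til\u{a} \cite{FS}: an ergodic stationary process whose spectral measure is continuous and carried by a symmetrized Kronecker set is Gaussian. From it we take the idea of changing the phases of spectral pieces independently. Our phases lie in a free group. The passage from such a symmetry to freeness with amalgamation resembles the free de Finetti theorem of K\"ostler and Speicher \cite{KS}.

The rigid masas lie in Shlyakhtenko's $A$-valued semicircular algebras \cite{Sh}. The closest earlier work is by Krogager and Vaes \cite{KV}, who used these algebras, with measures on free subsets of compact groups, to obtain masas of simple multiplicity in factors without Cartan subalgebras; see also \cite{HS}. Those papers compute the bimodule of a given algebra, whereas we recover the algebra from the bimodule.

The rest of this section fixes notation. Free Kronecker measures are defined and constructed in \S2. The theorem on single vectors is proved in \S3 and the rigidity theorem in \S4. The obstructions are in \S5.

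Let $X=[0,1]$ with Lebesgue measure $\lambda$, and identify $(A,\tau)$ with $L^\infty(X,\lambda)$. Write $\EA$ for the trace preserving expectation onto $A$, extended to $L^1(\M)$. Elements of $L^1(\M)$ and $L^2(\M)$ are regarded as operators affiliated with $\M$. The left and right actions of $A$ have a joint spectral measure on $X\times X$. For a Borel set $E\subset X\times X$ and $\xi\in L^2(\M)$, let $\xi_E$ be the image of $\xi$ under the spectral projection of $E$. Thus $\xi_{I\times J}=1_I\xi1_J$. The \emph{left-right-measure of} $\xi$ is
\[
\eta_\xi(E)=\norm{\xi_E}_2^2 .
\]
Two masas have the same invariant exactly when they can be identified with $L^\infty(X,\lambda)$ in such a way that their bimodules are isomorphic.

Every measure $\nu$ on $X\times X$ below is finite, with both marginals absolutely continuous with respect to $\lambda$. It has disintegrations
\[
\nu=\int\delta_t\otimes\nu^t\,d\lambda(t)=\int\nu_s\otimes\delta_s\,d\lambda(s).
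\]
We call $\nu$ \emph{diffuse} if almost all $\nu^t$ and $\nu_s$ have no atoms. We call it \emph{connected} if $\nu(I\times I^c)+\nu(I^c\times I)>0$ whenever $0<\lambda(I)<1$. For $\xi\in L^2(\M)$ one has, almost everywhere,
\begin{equation}\label{marg}
(\eta_\xi)^t(X)=\EA(\xi\xi^*)(t),\qquad(\eta_\xi)_s(X)=\EA(\xi^*\xi)(s).
\end{equation}
A vector in an $A,A$-bimodule is \emph{tame} if both marginals of its left-right-measure have bounded densities.

Let $\cD_n$ be the partition of $X$ into $2^n$ dyadic intervals. Since $A$ is maximal abelian,
\begin{equation}\label{pinch}
\Big\Vert\sum_{I\in\cD_n}1_Ix1_I-\EA(x)\Big\Vert_1\rightarrow0\qquad(x\in L^1(\M)).
\end{equation}
We use two results from the literature throughout. The first is the inequality of Haagerup and Pisier \cite{HP}: if $u_i$ are the canonical generators of a free group factor and $x_i$ are finitely many bounded operators, then
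\begin{equation}\label{HP}
\Big\Vert\sum_i x_i\otimes u_i\Big\Vert\le2\max\Big\{\Big\Vert\sum_i x_ix_i^*\Big\Vert,\Big\Vert\sum_i x_i^*x_i\Big\Vert\Big\}^{1/2}.
\end{equation}
The second is Speicher's theory of $A$-valued free cumulants $\kappa_k$ \cite{Sp}. The cumulant $\kappa_k(y_1,\dots,y_k)$ is a universal linear combination of the expressions obtained from the product $y_1\cdots y_k$ by inserting nested applications of $\EA$. The cumulants determine the $A$-valued moments. Mixed cumulants of subalgebras that are free over $A$ vanish.

\section{The Free Kronecker Class}

A measure on the circle is Kronecker when characters approximate every unimodular function in measure. On the square, the role of characters is played by the coboundaries $a(t)a(s)^{-1}$, and we allow non abelian values.

\begin{defn}\label{fk}
A measure $\eta$ on $X\times X$ is \emph{free Kronecker} if for every finite group $G$, every Borel map $\varphi:X\times X\to G$ and every $\epsilon>0$, there is a Borel map $a:X\to G$ with
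\[
\eta\{(t,s):a(t)a(s)^{-1}\ne\varphi(t,s)\}<\epsilon .
\]
\end{defn}

The property is preserved when the same measure preserving isomorphism is applied to both coordinates. It is enough to check it for a family of maps $\varphi$ that is dense for convergence in $\eta$-measure. We give one explicit example and then show that the property is typical.

\begin{prop}\label{example}
Let $Y$ be the free profinite group on a Cantor set $C$, and identify $Y$, with its Haar measure, with $(X,\lambda)$. Let $\sigma$ be a non atomic probability measure of full support on $C$. The image $\eta$ of $\sigma\otimes\lambda$ under $(k,s)\mapsto(ks,s)$ has both marginals equal to $\lambda$, and it is diffuse, connected and free Kronecker.
\end{prop}

\begin{proof}
Recall that $Y$ is a compact metrizable group topologically generated by $C$, and that every continuous map from $C$ to a finite group extends to a continuous homomorphism on $Y$. The marginals are Haar measure. The fibres are translates of $\sigma$ and of its image under inversion, so $\eta$ is diffuse.

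Suppose $\eta(I\times I^c)=\eta(I^c\times I)=0$. Then $kI=I$ modulo null sets for $\sigma$ almost all $k$. By continuity this holds for all $k\in C$, hence for all $k\in Y$. So $I$ is null or conull.

For the last property we may assume that $(k,s)\mapsto\varphi(ks,s)$ is locally constant on $C\times Y$. Then there is a finite quotient $s\mapsto\bar s\in Q$ of $Y$ such that $\varphi(ks,s)=\psi(k,\bar s)$, with $\psi$ locally constant. The permutations
\[
k\cdot(g,q)=(\psi(k,q)g,\ \bar kq)\qquad(k\in C)
\]
of $G\times Q$ extend to a continuous action of $Y$, which covers the translation action on $Q$. Define $a$ by $s\cdot(1,1)=(a(s),\bar s)$. Then $a(ks)a(s)^{-1}=\psi(k,\bar s)$ for all $k\in C$ and $s\in Y$.
\end{proof}

Let $\mathcal K$ be the set of measures on $X\times X$ with both marginals equal to $\lambda$. Each $\eta\in\mathcal K$ corresponds to the Markov operator $(Pf)(t)=\int f\,d\eta^t$ on $L^2(X)$. The strong-$*$ operator topology makes $\mathcal K$ a Polish space.

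\begin{prop}\label{generic}
The diffuse, connected, free Kronecker measures form a comeager subset of $\mathcal K$.
\end{prop}

\begin{proof}
Let $e_n$ be the expectation onto the functions measurable with respect to $\cD_n$. As $n$ grows, $\sum_{I\in\cD_n}\eta^t(I)^2$ decreases to the sum of the squared atoms of $\eta^t$. So $\eta$ is diffuse if and only if
\[
\inf_n\sum_{I\in\cD_n}\big(\norm{P1_I}_2^2+\norm{P^*1_I}_2^2\big)=0 .
\]
This is a $G_\delta$ condition. It is dense, since $e_nPe_n\to P$ and $e_nPe_n$ has a bounded kernel.

Put $T=(2+P+P^*)/4$. Require $\inf_k\langle T^kf,f\rangle=0$ for all $f$ in a countable dense set of mean zero functions. This is a $G_\delta$ condition, and it implies that $\eta$ is connected. It holds for $(1-\epsilon)\eta+\epsilon\lambda\otimes\lambda$, so it is dense.

Now fix $G$, $\epsilon$, and a map $\varphi$ that is constant on the squares of $\cD_n\times\cD_n$. For each $a$, the exceptional set in Defn.~\ref{fk} is a finite union of measurable rectangles. Hence the measures for which some $a$ works form an open set. Countably many such sets suffice, so it remains to prove that each is dense.

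Let $\eta\in\mathcal K$ and $m\ge n$. Divide each $I\in\cD_m$ into intervals $I_g$, $g\in G$, of equal length, and put $a=g$ on $I_g$. Write $\lambda_Z$ for normalized Lebesgue measure on $Z$, and set
\[
\eta'=\frac1{|G|}\sum_{I,J\in\cD_m}\eta(I\times J)\sum_{g\in G}\lambda_{I_{\varphi(I,J)g}}\otimes\lambda_{J_g}.
\]
Then $\eta'\in\mathcal K$, and $a(t)a(s)^{-1}=\varphi(t,s)$ holds $\eta'$ almost everywhere. The Markov operator of $\eta'$ satisfies $P'e_m=e_mPe_m$ and $P'^*e_m=e_mP^*e_m$. Therefore $\eta'\to\eta$ as $m\to\infty$.
\end{proof}

\section{Vectors of the Free Kronecker Class}

In this section $\eta$ is a diffuse free Kronecker measure and $A\subset\M$ is an arbitrary masa. Put
\[
\h_\eta=\{\xi\in L^2(\M):\eta_\xi\ll\eta\},\qquad\h^0_\eta=\{\xi\in\h_\eta:\xi\text{ is tame}\}.
\]
The space $\h_\eta$ is a closed sub-bimodule. The space $\h_\eta^0$ is an algebraic sub-bimodule, and it is stable under every map $\xi\mapsto\xi_E$. It is dense in $\h_\eta$, as one sees by cutting a vector on both sides with large projections of $A$.

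\begin{thm}\label{main}
Let $\xi,\zeta\in\h^0_\eta$.

$(i)$ The vector $\xi$ belongs to $\M$, and
\[
\norm\xi\le2\max\{\norm{\EA(\xi\xi^*)},\norm{\EA(\xi^*\xi)}\}^{1/2}.
\]

$(ii)$ The family $\h^0_\eta$ is circular over $A$. That is, $\EA(\xi)=\EA(\xi\zeta)=0$, and $\kappa_k(y_1,\dots,y_k)=0$ whenever $k\ge3$ and $y_1,\dots,y_k\in\h^0_\eta\cup(\h^0_\eta)^*$.
\end{thm}

The cumulants not listed in $(ii)$ are given by
\begin{equation}\label{cov}
\tau\big(a\,\EA(\xi b\zeta^*)\big)=\tau\big(\EA(\zeta^*a\xi)\,b\big)=\langle a\xi b,\zeta\rangle\qquad(a,b\in A).
\end{equation}
So the theorem says that all $A$-valued $*$-moments of $\h^0_\eta$ are determined by the Hilbert bimodule $\h_\eta$. Its proof comes after four lemmas.

For a finite Borel partition $\cE$ of $X\times X$, let $\mathbb F_\cE$ be the free group with basis $\cE$. Write $u_g$ for the canonical unitaries of a group von Neumann algebra.

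\begin{lem}\label{gauge}
There are a tracial von Neumann algebra containing $\M\vt L(\mathbb F_\cE)$, and a unitary $v$ in it that commutes with $A\otimes1$, such that
\[
v(\xi\otimes1)v^*=\sum_{E\in\cE}\xi_E\otimes u_E\qquad\text{for all }\xi\in\h_\eta .
\]
\end{lem}

\begin{proof}
Free groups are residually finite. So there are homomorphisms $\pi_k$ from $\mathbb F_\cE$ to finite groups $G_k$ such that each $g\ne1$ has $\pi_k(g)\ne1$ for all large $k$. Let $\varphi_k=\pi_k(E)$ on $E\in\cE$. Choose $a_k:X\to G_k$ such that the set
\[
Z_k=\{(t,s):a_k(t)a_k(s)^{-1}\ne\varphi_k(t,s)\}
\]
has $\eta(Z_k)<1/k$. The unitary $v_k=\sum_g1_{\{a_k=g\}}\otimes u_g$ of $A\otimes L(G_k)$ commutes with $A\otimes1$, and
\[
v_k(\xi\otimes1)v_k^*=\sum_{g\in G_k}\xi_{W_g}\otimes u_g,\qquad W_g=\{(t,s):a_k(t)a_k(s)^{-1}=g\}.
\]
For $\xi\in\h_\eta$ this gives
\[
\Big\Vert v_k(\xi\otimes1)v_k^*-\sum_E\xi_E\otimes u_{\pi_k(E)}\Big\Vert_2^2=2\eta_\xi(Z_k)\rightarrow0 .
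\]
Form the tracial ultraproduct of the algebras $\M\otimes L(G_k)$ along a free ultrafilter. The map $x\otimes u_g\mapsto(x\otimes u_{\pi_k(g)})_k$ preserves the trace, so it embeds $\M\vt L(\mathbb F_\cE)$ in the ultraproduct. Take $v=(v_k)_k$.
\end{proof}

\begin{lem}\label{bounded}
If $\xi\in\h_\eta$, $\EA(\xi\xi^*)\le1$ and $\EA(\xi^*\xi)\le1$, then $\xi\in\M$ and $\norm\xi\le2$.
\end{lem}

\begin{proof}
Fix $c>1$. Apply Lemma~\ref{gauge} to $\cE=\cD_n\times\cD_n$. It shows that
\[
y=\sum_{I,J\in\cD_n}1_I\xi1_J\otimes u_{I\times J}
\]
is unitarily conjugate to $\xi\otimes1$. In particular $|y|$ and $|\xi|$ have the same distribution. Put
\[
S=\sum_I1_I\xi\xi^*1_I,\qquad S'=\sum_J1_J\xi^*\xi1_J,\qquad r=1_{[0,c]}(S),\qquad r'=1_{[0,c]}(S').
\]
The operators $x_{IJ}=r1_I\xi1_Jr'$ satisfy
\[
\sum x_{IJ}x_{IJ}^*\le rSr\le c,\qquad\sum x_{IJ}^*x_{IJ}\le r'S'r'\le c .
\]
So they are bounded, and Eq.~\eqref{HP} gives $\norm{(r\otimes1)y(r'\otimes1)}\le2\sqrt c$.

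The support of $y-(r\otimes1)y(r'\otimes1)$ has trace at most $\tau(1-r)+\tau(1-r')$. The complement of this support has zero meet with $1_{(2\sqrt c,\infty)}(|y|)$. Hence
\begin{equation}\label{tail}
\tau\big(1_{(2\sqrt c,\infty)}(|\xi|)\big)\le\tau(1-r)+\tau(1-r').
\end{equation}
On the other hand, since $\EA(\xi\xi^*)\le1$,
\[
c\,\tau(1-r)\le\tau(S(1-r))\le\tau(1-r)+\norm{S-\EA(\xi\xi^*)}_1 .
\]
By Eq.~\eqref{pinch}, $\tau(1-r)\to0$ as $n\to\infty$. The same holds for $r'$. The left side of Eq.~\eqref{tail} does not depend on $n$, so it is zero. Now let $c$ decrease to $1$.
\end{proof}

After scaling, this is part $(i)$ of Thm.~\ref{main}. Let $\M_\eta$ be the von Neumann algebra generated by $A$ and $\h^0_\eta$. By Lemma~\ref{gauge}, each $\cE$ gives a trace preserving normal $*$-homomorphism
\begin{equation}\label{theta}
\theta_\cE:\M_\eta\to\M_\eta\vt L(\mathbb F_\cE),\qquad\theta_\cE(a)=a\otimes1,\quad\theta_\cE(\xi_E)=\xi_E\otimes u_E,
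\end{equation}
where $a\in A$, $\xi\in\h^0_\eta$ and $E\in\cE$. Put $D_\cE=(\mathrm{id}\otimes\tau)\theta_\cE$. This map is contractive for the operator norm.

\begin{lem}\label{free}
$1^\circ$. For $x\in\M_\eta$, $\norm{D_\cE(x)-\EA(x)}_2\to0$ along the directed set of finite Borel partitions.

$2^\circ$. Fix $\cE$. For $E\in\cE$ let $\N_E$ be the $*$-algebra generated by $A$ and $\{\xi_E:\xi\in\h^0_\eta\}$. The algebras $\N_E$, $E\in\cE$, are free over $A$.
\end{lem}

\begin{proof}
$1^\circ$. An \emph{$\cE$-monomial} is a product of elements of $A$, operators $\xi_E$ and operators $\xi_E^*$, with $\xi\in\h^0_\eta$ and $E\in\cE$. Its \emph{degree} is the element of $\mathbb F_\cE$ obtained by replacing these factors with $1$, $E$ and $E^{-1}$ respectively. A monomial $x$ of degree $g$ satisfies $\theta_\cE(x)=x\otimes u_g$. Since $\theta_\cE$ preserves the trace, monomials of different degrees are orthogonal. They span a dense subspace of $L^2(\M_\eta)$. So $D_\cE$ is the orthogonal projection onto the closed span of the monomials of trivial degree.

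If $\cE'$ refines $\cE$, an $\cE'$-monomial of trivial degree is also an $\cE$-monomial of trivial degree. Thus the projections $D_\cE$ decrease. They converge strongly to a projection $D$ whose range contains $L^2(A)$.

Let $b\in A$ be a unitary that is constant on the parts of a finite partition $\cP$, and let $\cE$ refine $\cP\times\cP$. Then $b\xi_Eb^*=\chi(E)\xi_E$, where $\chi(E)$ is the constant value of $b(t)\overline{b(s)}$ on $E$. Extend $\chi$ to a character of $\mathbb F_\cE$. A monomial $x$ of degree $g$ satisfies $bxb^*=\chi(g)x$. So $b$ commutes with the range of $D_\cE$, and hence with the range of $D$. These unitaries generate $A$, and $A$ is a masa. Therefore the range of $D$ is $L^2(A)$.

$2^\circ$. Let $x_l\in\N_{E_l}$ for $1\le l\le k$, with $E_l\ne E_{l+1}$ and $\EA(x_l)=0$. Let $\cE'$ refine $\cE$, and put
\[
y_l=\theta_{\cE'}(x_l)-D_{\cE'}(x_l)\otimes1 .
\]
Then $y_l$ is a finite sum of terms $z\otimes u_g$, where $g\ne1$ lies in the subgroup generated by the parts of $\cE'$ contained in $E_l$. These subgroups are free from one another, so $(\tau\otimes\tau)(y_1\cdots y_k)=0$.

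We have $\norm{y_l}\le2\norm{x_l}$. By $1^\circ$, $\norm{\theta_{\cE'}(x_l)-y_l}_2\to0$ as $\cE'$ is refined. Since $\theta_{\cE'}$ preserves the trace, $\tau(x_1\cdots x_k)=0$. Replacing $x_1$ by $ax_1$, $a\in A$, gives $\EA(x_1\cdots x_k)=0$.
\end{proof}

Diffuseness has not been used so far. It enters through the next lemma.

\begin{lem}\label{small}
Given $\xi_1,\dots,\xi_k\in\h^0_\eta$ and $\epsilon>0$, there is a finite Borel partition $\cE$ with $\norm{(\xi_l)_E}\le\epsilon$ for all $l$ and all $E\in\cE$.
\end{lem}

\begin{proof}
Let $\nu=\sum_l\eta_{\xi_l}$. Since $\nu\ll\eta$, the measure $\nu$ is diffuse. Its fibres have uniformly bounded mass. After changes on null sets, the functions
\[
f(t,s)=\nu^t([0,s]),\qquad g(t,s)=\nu_s([0,t])
\]
are Borel and bounded. Put $\delta=\epsilon^2/4$. Partition $X\times X$ according to the integer parts of $f/\delta$ and $g/\delta$.

The distribution function of a non atomic measure pushes it forward to Lebesgue measure on an interval. So each part $E$ has mass at most $\delta$ in almost every fibre of $\nu$, in both directions. By Eq.~\eqref{marg} and Lemma~\ref{bounded}, $\norm{(\xi_l)_E}\le2\sqrt\delta=\epsilon$.
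\end{proof}

\begin{proof}[Proof of Thm.~\ref{main}]
Only $(ii)$ remains. For the partition with one part, $\xi$ and $\xi\zeta$ are monomials of non trivial degree. They are therefore orthogonal to $A$.

Let $k\ge3$ and $\epsilon>0$. If $y=\zeta^*$ with $\zeta\in\h^0_\eta$, write $y^E=(\zeta_E)^*$; if $y\in\h^0_\eta$, write $y^E=y_E$. By Lemma~\ref{small}, choose $\cE$ with $\norm{y_l^E}\le\epsilon$ for all $l$ and $E$. Mixed cumulants vanish by Lemma~\ref{free}, so
\[
\kappa_k(y_1,\dots,y_k)=\sum_{E\in\cE}\kappa_k(y_1^E,\dots,y_k^E).
\]
The map $\EA$ is contractive on every $L^p(\M)$. By H\"older's inequality, each nested expectation of $y_1^E\cdots y_k^E$ has $L^1$ norm at most $\epsilon^{k-2}\norm{y_1^E}_2\norm{y_2^E}_2$. Also $\sum_E\norm{y_l^E}_2^2=\norm{y_l}_2^2$. The Cauchy--Schwarz inequality now gives
\[
\norm{\kappa_k(y_1,\dots,y_k)}_1\le C_k\,\epsilon^{k-2}\norm{y_1}_2\norm{y_2}_2 ,
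\]
where $C_k$ depends only on $k$. Since $\epsilon$ is arbitrary, the cumulant is zero.
\end{proof}

\section{Spectrally Rigid Masas}

Let $\eta\in\mathcal K$ be diffuse, connected and free Kronecker, and let $m:X\times X\to\mathbb N$ be Borel. Consider the bimodule
\[
H=\int^\oplus_{X\times X}\C^{m(t,s)}\,d\eta(t,s),
\]
on which $A=L^\infty(X,\lambda)$ acts through $t$ on the left and through $s$ on the right. Write $H^+=H$, and let $H^-$ be the conjugate bimodule.

We apply Shlyakhtenko's construction \cite{Sh}, in the form presented in \cite{KV}, to the symmetric bimodule $H^+\oplus H^-$. It produces a tracial von Neumann algebra $\M_H\supset A$ with
\begin{equation}\label{fock}
L^2(\M_H)=L^2(A)\oplus\bigoplus_{k\ge1}\ \bigoplus_{w\in\{+,-\}^k}H^{w_1}\otimes_A\cdots\otimes_AH^{w_k}.
\end{equation}
The algebra is generated by $A$ and the operators $c(\xi)=\ell(\xi)+\ell(\bar\xi)^*$, where $\xi\in H$ is tame and $\ell$ denotes left creation. As a vector, $c(\xi)$ is $\xi$. These operators are circular over $A$ in the sense of Thm.~\ref{main}, with covariance given by Eq.~\eqref{cov}.

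\begin{thm}\label{rigid}
$(i)$ $\M_H$ is a $\mathrm{II}_1$ factor, and $A\subset\M_H$ is a singular masa.

$(ii)$ $A$ is spectrally rigid. More precisely, let $B\subset\N$ be a masa in a tracial von Neumann algebra. Every trace preserving isomorphism $A\to B$ that identifies the two measure-multiplicity invariants extends to a trace preserving isomorphism $\M_H\to\N$.

$(iii)$ If the essential range of $m$ is a multiplicative subsemigroup $S$ of $\mathbb N$, then $Puk(A)=S$.
\end{thm}

To prove this we need the invariant of $A$. For $w\in\{+,-\}^k$, let $\eta^{(w)}$ be the law of the following random path $\mathbf t=(t_0,\dots,t_k)$. The point $t_0$ has law $\lambda$. Given the earlier points, $t_l$ has law $\eta^{t_{l-1}}$ if $w_l=+$, and law $\eta_{t_{l-1}}$ if $w_l=-$. The $l$-th \emph{edge} of the path is $e_l=(t_{l-1},t_l)$ in the first case and $e_l=(t_l,t_{l-1})$ in the second. Each edge has law $\eta$.

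By the definition of the relative tensor product, the summand of Eq.~\eqref{fock} indexed by $w$ is
\begin{equation}\label{paths}
\int^\oplus\C^{m(e_1)\cdots m(e_k)}\,d\eta^{(w)}(\mathbf t),
\end{equation}
with $A$ acting through $t_0$ on the left and through $t_k$ on the right. Let $\Omega$ be the disjoint union of these path spaces, including $(X,\lambda)$ for $k=0$. Put $\partial\mathbf t=(t_0,t_k)$.

\begin{lem}\label{endpoints}
The map $\partial:\Omega\to X\times X$ is injective on a conull Borel set.
\end{lem}

\begin{proof}
Let $\cE_n=\cD_n\times\cD_n$. For a path $\mathbf t$ of type $w$, put
\[
\gamma_n(\mathbf t)=E_1^{w_1}\cdots E_k^{w_k}\in\mathbb F_{\cE_n},
\]
where $E_l$ is the square containing $e_l$, and the signs are read as exponents $\pm1$.

Fix $n$. Choose $\pi_j$ and $a_j$ for $\cE_n$ as in the proof of Lemma~\ref{gauge}, but with $\eta(Z_j)<2^{-j}$. By the Borel--Cantelli lemma, almost every path has no edge in $Z_j$ once $j$ is large. Multiplying along such a path gives
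\begin{equation}\label{hol}
a_j(t_0)a_j(t_k)^{-1}=\pi_j(\gamma_n(\mathbf t))\qquad\text{for all large }j.
\end{equation}
Discard the paths for which this fails for some $n$. Discard also those with $t_{l-1}=t_{l+1}$ for some $l$; they form a null set because $\eta$ is diffuse.

Suppose two of the remaining paths, $\mathbf t$ and $\mathbf t'$, have the same endpoints. Eq.~\eqref{hol} gives $\gamma_n(\mathbf t)=\gamma_n(\mathbf t')$ for every $n$. The $l$-th and $(l+1)$-st letters of $\gamma_n(\mathbf t)$ can cancel only if $t_{l-1}$ and $t_{l+1}$ lie in one interval of $\cD_n$. So both words are reduced for large $n$. It follows that the paths have the same type, and that $t_l$ and $t_l'$ lie in the same interval of $\cD_n$ for all large $n$. Hence $\mathbf t=\mathbf t'$.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{rigid}]
By Eq.~\eqref{paths} and Lemma~\ref{endpoints}, the bimodule $L^2(\M_H)\ominus L^2(A)$ is carried by the mutually singular measures $\partial_*\eta^{(w)}$, $w\ne\emptyset$. Its multiplicity at $\partial\mathbf t$ is $m(e_1)\cdots m(e_k)$. In particular $L^2(\M_H)$ has finite multiplicity almost everywhere.

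$(i)$ For $w\ne\emptyset$, the conditional law of $t_k$ given $t_0$ has no atoms, because the last step has none. So $\partial_*\eta^{(w)}$ vanishes on the graph of every Borel map $X\to X$. If a unitary $u$ normalizes $A$, then $\eta_u$ is carried by such a graph. Thus $u$ has no component in $L^2(A)^\perp$, and $u\in A$. This shows that $A$ is a masa and that it is singular.

A central projection of $\M_H$ lies in $A$, say it is $1_I$. It commutes with $c(\xi)$, where $\xi$ is the constant section equal to the first basis vector. Since $\eta_\xi=\eta$, we get $\eta(I\times I^c)=\eta(I^c\times I)=0$. Connectedness makes $I$ null or conull. So $\M_H$ is a factor. It is finite and diffuse, hence of type $\mathrm{II}_1$.

$(ii)$ Identify $B$ with $A$ by the given isomorphism. Then there is an $A,A$-bimodular unitary $U:L^2(\M_H)\to L^2(\N)$. If $\xi\in H$ is tame, then $U\xi$ is tame and $\eta_{U\xi}=\eta_\xi\ll\eta$.

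Apply Thm.~\ref{main} to the masa $A\subset\N$. The vectors $U\xi$ belong to $\N$ and form a circular family over $A$. By Eq.~\eqref{cov} they have the same covariance as the operators $c(\xi)$. So the two families have the same $A$-valued $*$-moments. Consequently there is a trace preserving normal embedding
\[
\Theta:\M_H\to\N,\qquad\Theta|_A=\mathrm{id},\quad\Theta(c(\xi))=U\xi .
\]
Extend $\Theta$ to the $L^2$ spaces. Then $U^*\Theta$ is a bimodular isometry of $L^2(\M_H)$ into itself. It decomposes over $X\times X$ into isometries of finite dimensional fibres, so it is onto. Hence $\Theta$ is onto $L^2(\N)$, and $\Theta(\M_H)=\N$.

$(iii)$ Almost every product $m(e_1)\cdots m(e_k)$ lies in $S$. Each element of $S$ already occurs with positive measure for $k=1$.
\end{proof}

\begin{cor}
Every nonempty multiplicative subsemigroup of $\mathbb N$ is the Puk\'anszky invariant of a spectrally rigid singular masa in a $\mathrm{II}_1$ factor. In particular there are continuum many pairwise non conjugate spectrally rigid singular masas, and there is one with Puk\'anszky invariant $\{1\}$.
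\end{cor}

\begin{proof}
Take $\eta$ from Prop.~\ref{example}. It has no atoms, so $m$ can be given any prescribed essential range. Distinct sets of primes generate distinct semigroups.
\end{proof}

\section{Measures Excluded from the Hyperfinite and Free Group Factors}

The ambient algebra in Thm.~\ref{main} is arbitrary. We now use this to find measures that a given factor cannot support.

\begin{thm}\label{nonamenable}
Let $\eta$ be a diffuse free Kronecker measure and let $A\subset\M$ be a masa. If the left-right-measure of $A$ is not singular to $\eta$, then $\M_\eta$ is not amenable.
\end{thm}

\begin{proof}
The hypothesis says that $\h_\eta\ne0$. Choose $0\ne\xi\in\h^0_\eta$ and $\epsilon>0$. By Lemma~\ref{small}, choose $\cE$ with $\norm{\xi_E}\le\epsilon$ for all $E\in\cE$.

Suppose $\M_\eta$ is amenable. Then its left and right actions on $L^2(\M_\eta)$ are jointly continuous for the minimal tensor norm \cite{Co}. Using this, and then applying $\theta_\cE$ from Eq.~\eqref{theta} to the first tensor factor, we get
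\[
\norm\xi_2^2=\sum_E\norm{\xi_E}_2^2\le\Big\Vert\sum_E\xi_E\otimes\overline{\xi_E}\Big\Vert_{\min}=\Big\Vert\sum_E\xi_E\otimes u_E\otimes\overline{\xi_E}\Big\Vert_{\min}.
\]
The operators $\sum_E\xi_E\xi_E^*=D_\cE(\xi\xi^*)$ and $\sum_E\xi_E^*\xi_E=D_\cE(\xi^*\xi)$ have norm at most $\norm\xi^2$. So by Eq.~\eqref{HP} the right side is at most $2\epsilon\norm\xi$. This is false for small $\epsilon$.
\end{proof}

\begin{cor}\label{excluded}
A diffuse free Kronecker measure is singular to the left-right-measure of every masa in $\mathcal R$, and of every masa in $L(\mathbb F_n)$, $2\le n<\infty$. This holds for every identification of the masa with $L^\infty(X,\lambda)$. In particular it holds for a comeager set of measures in $\mathcal K$.
\end{cor}

\begin{proof}
Subalgebras of $\mathcal R$ are amenable, so the first assertion follows from Thm.~\ref{nonamenable}. Applied to a Bernoulli masa, whose left-right-measure is the product class \cite{NS}, it shows that $\eta\perp\lambda\otimes\lambda$.

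Now let $\M=L(\mathbb F_n)$. The algebra $\M_\eta$ is generated by $A$ and by elements whose left-right-measures are singular to $\lambda\otimes\lambda$. Hayes \cite{H1}, extending Voiculescu \cite{Vo}, proved that such an algebra has zero $1$-bounded entropy in the presence of $\M$. A diffuse subalgebra of $L(\mathbb F_n)$ with this property is amenable, by \cite{H2} together with \cite{BC} or \cite{BoC}. So Thm.~\ref{nonamenable} applies again. The last assertion follows from Prop.~\ref{generic}.
\end{proof}

The left-right-measure of a masa in a $\mathrm{II}_1$ factor is invariant under the flip of the coordinates, and it charges every rectangle with sides of positive measure. These conditions are not sufficient, even when the product class is a summand.

\begin{cor}
Let $\eta\in\mathcal K$ be diffuse, connected and free Kronecker, and let $\check\eta$ be its flip. If the left-right-measure of a masa dominates $\eta$, then it dominates $\partial_*\eta^{(w)}$ for every $w\ne\emptyset$. Consequently no masa has left-right-measure $[\eta+\check\eta+\lambda\otimes\lambda]$.
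\end{cor}

\begin{proof}
The bimodule of the masa contains a copy of $H=L^2(X\times X,\eta)$. As in the proof of Thm.~\ref{rigid}$(ii)$, $\M_H$ embeds in the ambient algebra by a map that is the identity on $A$. This proves the first statement.

Let $\nu=\partial_*\eta^{(+,+)}$. By Lemma~\ref{endpoints}, $\nu$ is singular to $\eta$ and to $\check\eta$. It remains to show that $\nu\perp\lambda\otimes\lambda$.

Apply Defn.~\ref{fk} with $G=\mathbb Z/n\mathbb Z$, $\varphi\equiv1$ and $\epsilon=n^{-2}$. The numbers $\lambda\{a=g\}$ and $\lambda\{a=g+1\}$ differ by at most $n^{-2}$, so each is at most $2/n$. The set $\{(t,s):a(t)-a(s)=2\}$ therefore has product measure at most $2/n$. Its $\nu$-measure is at least $1-2n^{-2}$. Let $n\to\infty$.
\end{proof}

\begin{rem}
We have not decided whether $\mathcal R$ contains a spectrally rigid singular masa. By Thm.~\ref{nonamenable} the factors $\M_H$ are not amenable, so an example in $\mathcal R$ would need a different construction.
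\end{rem}

\end{document}
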